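# The stable range of the moduli spaces of rank two bundles on surfaces

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $(X,H)$ be a polarized smooth complex projective surface with canonical class $K$, and let $I\in\operatorname{Pic}(X)$. We write $\mathfrak M(I,d)^0$ for the moduli space of $\mu$-stable rank two bundles with determinant $I$ and $c_2=d$. For large $d$ this space is irreducible and generically smooth [Do2, GL, OG], and its topology is expected to stabilize. In this paper we study how fast this happens.

Gauge theory supplies the candidate for the limit. Let $P_d$ be the associated SO(3) or SU(2) bundle, and let $\mathcal B(P_d)^*$ be the space of irreducible connections modulo gauge transformations of determinant one. By Donaldson's theorem [DK], the anti-self-dual connections define an inclusion
$$\ell(d):\mathfrak M(I,d)^0\longrightarrow \mathcal B(P_d)^* .$$
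For $S^4$, Atiyah and Jones [AJ] conjectured that the analogous map is a homology and homotopy equivalence in a range growing with $d$. Taubes [Ta] proved a limiting form of this on every four-manifold. The conjecture was proved for $S^4$ in a range of about $d/2$ [BHMM], and then for ruled and rational surfaces [HM, Ga]. On the algebro-geometric side, the Betti numbers of the moduli of torsion free sheaves are known to stabilize on several classes of surfaces, and Coskun and Woolf [CW] conjectured that they always do. For an arbitrary surface, J. Li [Li] proved that $\ell(d)$ is an isomorphism on $H_i(\,\cdot\,;\mathbb Q)$ for $i\le 2$ and $d$ large.

We extend Li's theorem to all homotopy groups, in a range that is optimal up to an additive constant. A map is *$q$-connected* if it is bijective on $\pi_i$ for $i<q$ and surjective on $\pi_q$. Let $\mathfrak N(I,d)\subset\mathfrak M(I,d)^0$ be the smooth open subset where $H^2(\operatorname{ad}E)=0$.

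**Theorem 0.1.** *There is a constant $c=c(X,H,I)$ such that for $d\ge c$, both $\ell(d)$ and its restriction to $\mathfrak N(I,d)$ are $(d-c)$-connected.*

In particular, with $b_j=b_j(X)$, the Betti numbers of $\mathfrak M(I,d)^0$ in degrees below $d-c$ are the coefficients of
$$\frac{(1+t)^{b_1}(1+t^3)^{b_1}}{(1-t^2)^{b_2}(1-t^4)} .$$

**Theorem 0.2.** *Suppose $I+K$ is divisible by $2$ in $H^2(X,\mathbb Z)$, and put $N=d+\frac14(K^2-I^2)-2\chi(\mathcal O_X)$. For large $d$, the map $\mathfrak N(I,d)\to\mathcal B(P_d)^*$ is not $(N+1)$-connected. If $K\cdot H\le0$, neither is $\ell(d)$.*

So the connectivity is exactly $d+O(1)$ for $\mathfrak N(K,d)$ on every surface. It is also exactly $d+O(1)$ for the whole SU(2) moduli space on K3 and abelian surfaces. When $I+K$ is not even, we do not determine the best slope. We also prove no upper bound for $\ell(d)$ itself when $K\cdot H>0$.

For torsion free sheaves the range doubles. Let $\overline{\mathcal M}_d$ be the stack of $\mu$-stable torsion free rank two sheaves with $c_2=d$ and an isomorphism $\det E\cong I$. The classifying space $\mathcal B_d$ of the gauge group is a component of the space of sections of a $BSU(2)$-bundle over $X$. Let $\overline{\mathcal B}_d$ be obtained by replacing the fibre by $BSU$. The K-theory class of the universal sheaf gives a map $\overline{\mathcal M}_d\to\overline{\mathcal B}_d$.

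**Theorem 0.3.** *For $d\ge c$, the map $\overline{\mathcal M}_d\to\overline{\mathcal B}_d$ is $(d-c)$-connected. If no line bundle has degree $\frac12 I\cdot H$, it is $(2d-c\sqrt d)$-connected. For $X=\mathbb P^2$ and $I=\mathcal O(-1)$, it is not $2d$-connected.*

The hypothesis of the second assertion holds when $I\cdot H$ is odd. Under it, $\overline{\mathcal M}_d$ is a $\mu_2$-gerbe over the projective Gieseker moduli space.

We now describe the proof. As in [Li], the first step is to compare the moduli space with its boundary. Call a torsion free sheaf $E$ *regular* if $E^{\vee\vee}$ is $\mu$-stable and $H^2(\operatorname{ad}E^{\vee\vee})=0$. Let $\overline{\mathcal N}_d\subset\overline{\mathcal M}_d$ be the stack of regular sheaves, and $\mathcal N_d$ its locally free locus. The inclusion of a locally free locus is always denoted by $j$.

**Theorem 0.4.** *Let $d\ge c$.*

1. *If $\Lambda$ is a local system on $\mathcal B_d$, then $H^i(\overline{\mathcal N}_d,j_!\Lambda)=0$ for $i<d-c$.*
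2. *If $\Lambda$ is any local system on $\mathcal N_d$, possibly of infinite rank, then $H^i(\overline{\mathcal N}_d,j_!\Lambda)=0$ for $i\le1$.*
3. *If no line bundle has degree $\frac12I\cdot H$ and $\Lambda$ is as in (1), then $H^i(\overline{\mathcal M}_d,j_!\Lambda)=0$ for $i<2d-c\sqrt d$.*

Li proves his vanishing theorem by restricting to a curve. We instead decompose a space of stable pairs in two ways, as in Thaddeus' work [Th], and apply Artin's vanishing theorem to the pieces.

The second step concerns the boundary itself. Let $F$ be a regular bundle with $c_2=d-l$, and let $Q$ be the Quot scheme of its subsheaves of colength $l$. Let $T$ be a small regular neighbourhood of $Q$ in the coarse space of $\overline{\mathcal N}_d$. The universal family on $Q$ extends to $T$, because the obstruction is a $\mu_2$-gerbe. Let $T^\circ\subset T$ be the locally free locus.

**Theorem 0.5.**

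1. *For $l\ge2$, the map $T^\circ\to\mathcal B_d$ is $l$-connected.*
2. *For any bundle $F$ and any rank one local system $\Lambda$ on $\overline{\mathcal B}_d$, we have $H^i(\overline{\mathcal B}_d,Q;\Lambda)=0$ for $i\le 2l-c$.*

Here we use factorization homology [Lu]. The idea of deducing stability from a vanishing line for an iterated bar construction comes from [GKR].

The last step is to collapse each Quot scheme to a point and show that the resulting space is acyclic in a range. This takes the place of Taubes' theorem, and is in the spirit of Gaitsgory's contractibility theorem [Gai].

Section 1 contains dimension estimates and the form of Artin vanishing that we need. Theorems 0.4 and 0.5 are proved in §2 and §3, and the main theorems in §4.

## 1. Preliminaries

We may assume $H$ very ample. Stability means $\mu$-stability, and line bundles are written additively. The letter $c$ denotes constants depending only on $(X,H,I)$. Cohomology is taken in the analytic topology, with coefficients in a field $\Bbbk$.

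Let $\mathcal V_d\supset\mathcal S_d\supset\mathcal M_d\supset\mathcal N_d$ be the stacks of all, semistable, stable and regular rank two bundles with $c_2=d$ and an isomorphism $\det E\cong I$. A bar denotes the corresponding stack of torsion free sheaves. Put $v_d=4d-I^2-3\chi(\mathcal O_X)$. We use the following standard facts.

- Each of these stacks is locally defined by $e$ equations in a smooth stack of dimension $v_d+e$, for some $e$.
- $\overline{\mathcal N}_d$ is smooth. It is nonempty and connected for $d\ge c$ [GL, OG].
- In a flat family of rank two torsion free sheaves, the non-locally free members are locally defined by one equation. So $j$ is affine.

The gerbe $\mathcal M_d\to\mathfrak M(I,d)^0$ is pulled back from $\mathcal B_d\to\mathcal B(P_d)^*$. Hence $\ell(d)$ and $\mathcal M_d\to\mathcal B_d$ have the same homotopy fibre, and we work with the latter map.

Obstruction theory gives $\pi_1\overline{\mathcal B}_d=H_1(X,\mathbb Z)$ and an exact sequence
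$$\pi_4SU(2)=\mathbb Z/2\longrightarrow\pi_1\mathcal B_d\longrightarrow H_1(X,\mathbb Z)\longrightarrow0 .\tag{1.1}$$
The group $\pi_1\mathcal B_d$ is abelian. Indeed, the commutator of two gauge transformations factors through a section of a bundle with fibre $S^3\wedge S^3$, and such a section is null-homotopic.

**Lemma 1.1.** *Let $S\to\mathcal B$ be a map of connected complexes of finite type, inducing an isomorphism of abelian fundamental groups. If $H^i(\mathcal B,S;\Lambda)=0$ for $i\le q$ and all rank one local systems $\Lambda$ over fields, then the map is $q$-connected.*

*Proof.* The lowest nonzero relative homology group of the universal covers is finitely generated over $\mathbb Z[\pi_1]$. So it has a quotient which is a field. This quotient defines a local system $\Lambda$ with nonzero relative cohomology in the same degree. Now apply the Hurewicz theorem. ∎

We say that a weakly constructible complex $\mathcal K$ has *depth $\ge v$* if $\mathcal K[v]\in{}^pD^{\ge0}$. The following properties are standard. See [MS], where infinite rank is allowed, and [HaL, GM] for the last assertion.

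- **(D1)** A local system on a smooth $v$-fold has depth $\ge v$. Smooth pull-back raises depth by the relative dimension. Restriction to a subset locally defined by $e$ equations lowers it by at most $e$.
- **(D2)** Depth $\ge v$ is preserved by $Ri_*$ for open immersions and by $Rf_!$ for affine maps. A proper direct image with fibres of dimension $\le e$ lowers depth by at most $e$. In particular, on an affine variety $H^i_c(\mathcal K)=0$ for $i<v$.
- **(D3)** If $Z$ is closed and $\mathcal K$ has depth $\ge v$, then $H^i_Z(\mathcal K)=0$ for $i<v-\dim Z$. If $Y$ is locally defined by $e$ equations in a smooth $(v+e)$-fold, then $Y\setminus Z\to Y$ is $(v-\dim Z-1)$-connected.

The next lemma removes the term $O(\sqrt d)$ from Donaldson's bound [Do2] on the obstructed locus.

**Lemma 1.2.**

1. *Let $\xi$ be a numerical class with $\xi\cdot H\le |K\cdot H|$. The bundles with a saturated line subsheaf $L$ such that $I-2L\equiv\xi$ form a subset of $\mathcal V_d$ of dimension at most $3d+\xi^2/4-\xi\cdot K/2+c$.*
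2. *The set $\overline{\mathcal S}_d\setminus\overline{\mathcal N}_d$ is closed, of dimension at most $3d+c$.*

*Proof.* (1) Such a bundle is an extension of $(I-L)\otimes I_Z$ by $L$, where $Z$ has length $n=d+(\xi^2-I^2)/4$. Modulo automorphisms, these extensions depend on at most $h^1(\mathcal O_X)+2n+\operatorname{ext}^1-\hom$ parameters. We have $\operatorname{ext}^1-\hom=n-\chi(-\xi)+\operatorname{ext}^2$, and $\operatorname{ext}^2\le h^0(K+I-2L)\le c$. Riemann–Roch gives the bound.

(2) By duality, $H^2(\operatorname{ad}F)\neq0$ means that there is a nonzero traceless map $\theta:F\to F\otimes K$. In a one-parameter family, such a map can be rescaled so that it specializes to one on the double dual of the special member. This gives closedness. The subsheaves of colength $l$ of a bundle form a variety of dimension $3l$ [EL], so it suffices to treat bundles.

If $F$ is strictly semistable, or if $\det\theta=0$, then $F$ has a line subsheaf with $0\le\xi\cdot H\le|K\cdot H|$. The bound then follows from (1) and the Hodge index theorem.

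Suppose $\det\theta\ne0$. It varies in the fixed space $H^0(2K)$, so we may fix it. Assume it vanishes to order at least two along an integral curve $\Gamma$. If $\theta|_\Gamma=0$, divide $\theta$ by the equation of $\Gamma$. Otherwise $\theta|_\Gamma$ is nilpotent. Put
$$S=\ker(\theta|_\Gamma),\qquad S'=F|_\Gamma/S,\qquad F'=\ker(F\to S'),\qquad\delta=\chi(S)-\chi(S').$$
Then $F'$ is locally free. A computation at the generic point of $\Gamma$ shows that $\theta$ preserves $F'$ and is divisible on $F'$ by the equation of $\Gamma$.

Since $\theta$ embeds $S'$ in a bounded twist of $S$, we have $\delta\ge-c$. Also $c_2(F)-c_2(F')=\delta/2+O(1)$. The bundle $F$ is recovered from the quotient $F'|_\Gamma\to S$. The tangent space to the Quot scheme at this quotient is $\operatorname{Hom}(S'(-\Gamma),S)$, of dimension at most $\delta+c$. So this step accounts for at most $2(c_2(F)-c_2(F'))+c$ parameters.

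After boundedly many such steps we reach a pair $(F'',\theta'')$ for which $\det\theta''$ has reduced divisor. Its spectral double cover is normal and belongs to a bounded family. The bundle $F''$ is the direct image of a reflexive rank one sheaf on this cover, so it lies in countably many families of bounded dimension. Its instability is bounded, so $c_2(F'')\ge-c$ by Bogomolov's inequality and the Hodge index theorem. Altogether $F$ depends on at most $2d+c$ parameters. ∎

**Lemma 1.3.** *Let $W\to\operatorname{Hilb}^nX$ be an affine morphism whose image consists of local complete intersections. If $\mathcal K$ has depth $\ge v$ on $W$, then $H^i_c(W,\mathcal K)=0$ for $i<v-n-c\sqrt n$.*

*Proof.* Fix a smooth ample curve in $X$, with affine complement $V$. Remove a nonempty finite set of points $p$ from the curve, so that the remaining affine curve $C$ has trivial normal and cotangent bundles. Split a subscheme into its parts supported at the points $p$, on $C$ and on $V$, of lengths $n_p$, $n_1$ and $n_2$.

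*At $p$* we stratify by the Hilbert function $h$. Let $\nu$ be the order of the ideal, and put $e_i=h(i-1)-h(i)$ for $i\ge\nu$, so that $\sum e_i=\nu$. By Iarrobino [Ia], the stratum is smooth of dimension $n_p-\sum e_i(e_i+1)/2$. It is an affine space bundle over a projective variety of dimension $\sum(e_i+1)e_{i+1}$. For a complete intersection, all $e_i\le1$ by Macaulay's theorem. The two dimensions are then $n_p-\nu$ and at most $2\nu$, and $\nu\le\sqrt{2n}$.

*Along $C$*, the formal neighbourhood in $X$ is isomorphic to that in $T^*C$. So the subschemes of length $n_1$ supported on $C$ are stratified by smooth varieties of dimension $n_1$, each an affine space bundle over a product of symmetric powers of $C$ [Na, Ch. 7 and 9]. These strata are affine.

*On $V$*, the scheme $\operatorname{Hilb}^{n_2}V$ is smooth and projective over the affine variety $\operatorname{Sym}^{n_2}V$, with fibres of dimension at most $n_2$.

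Thus each stratum of $\operatorname{Hilb}^nX$ that meets the image of $W$ is smooth of codimension at most $\sum n_p+n_1+c\sqrt n$. It maps to an affine variety by an affine map followed by a proper map with fibres of dimension at most $n_2+c\sqrt n$. The lemma follows from (D1), (D2) and excision. ∎

## 2. Bundles with a map to a line bundle

In this section we prove Theorem 0.4. Fix $\lambda\in(1,2]$ and assume $d$ large. Put $m=\lceil(\lambda d/H^2)^{1/2}\rceil$ and $R=mH$. Let $Y$ be the stack of pairs $(E,\phi)$ with
$$E\in\mathcal V_d,\qquad 0\ne\phi:E\to R,\qquad\mu(\ker\phi)<\mu(E).$$
Let $Y^{ss}$ be the open part where $E$ is semistable.

For an effective divisor $D$ put
$$M=R-D,\qquad L=I-M,\qquad\xi=M-L,\qquad n=d+(\xi^2-I^2)/4 .$$
We consider only those $D$ with $\xi\cdot H>0$ and $n\ge0$. By the Hodge index theorem they lie in finitely many numerical classes. Moreover $\xi\cdot K$ and $\xi\cdot I$ are $O(\sqrt d)$, and $n=O(d)$. Define two subsets of $Y$.

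- $W_D^+$ consists of the extensions $0\to L\to E\to M\otimes I_Z\to0$, with $\phi$ induced by $M\subset R$.
- $W_D^-$ consists of the extensions $0\to M\to E\to L\otimes I_Z\to0$, together with a map $\phi$ extending $M\subset R$.

In both cases $Z$ is a local complete intersection of length $n$. The image of $\phi$ and the Harder–Narasimhan filtration of $E$ give two decompositions
$$Y=\bigsqcup_D W_D^+,\qquad Y\setminus Y^{ss}=\bigsqcup_D W_D^- .\tag{2.1}$$
In each of them $D\cdot H$ is semicontinuous, and $D$ varies continuously on the level sets of $D\cdot H$. By excision and the Leray spectral sequence, a vanishing range for $H^*_c$ that is common to all the pieces holds for their union.

**Lemma 2.1.** *$Y$ is a separated algebraic space of finite type, and the maps $W_D^\pm\to\operatorname{Hilb}^nX$ are affine.*

*Proof.* Finiteness follows from (2.1). If $g$ is an automorphism of a point of $W_D^+$, then $g-1\in\operatorname{Hom}(M\otimes I_Z,L)=0$.

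For separatedness, consider two families over a disc with coordinate $t$. Let $g$ be an isomorphism between them for $t\ne0$, so that $\det g=1$ and $\phi'g=\phi$. Suppose $g$ has a pole of order $a>0$. Then so does $g^{-1}=\operatorname{adj}g$. The map $g_0=(t^ag)|_{t=0}$ has rank one, and $\phi_0'g_0=0$ and $\phi_0\operatorname{adj}g_0=0$. Hence $g_0$ induces a nonzero map $E_0/\ker\phi_0\to\ker\phi_0'$. This contradicts the condition on slopes.

The space $W_D^+$ is the locally free locus in the linear scheme over $\operatorname{Hilb}^nX$ with fibres $\operatorname{Ext}^1(M\otimes I_Z,L)$. For a point of $W_D^-$, the bundle $E$ is the fibre product of $R\to R|_D$ and a unique map $\psi:L\otimes I_Z\to R|_D$. So $W_D^-$ is the locally free locus in the linear scheme with fibres $\operatorname{Hom}(L\otimes I_Z,R|_D)$. Since $j$ is affine, both maps are affine. ∎

**Lemma 2.2.**

1. *If $\mathcal K$ has depth $\ge v_d$ on $\mathcal V_d$, then $H^i_c(W_D^+,\mathcal K)=0$ for $i<2d-c\sqrt d$.*
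2. *If $\Lambda$ is a local system on $W_D^-$, then $H^i_c(W_D^-,\Lambda)=0$ for $i<d+R^2/2-c\sqrt d$.*
3. *If $D\cdot H\le m$ and $\mathcal K\in D^{\ge0}(\mathcal V_d)$, then $H^i_c(W_D^-,\mathcal K)=0$ for $i\le1$.*

*Proof.* (1) $W_D^+$ is open in the linear stack over $\mathcal V_d$ with fibres $\operatorname{Hom}(E,M)$. Locally, this stack is defined by $\operatorname{ext}^1(E,M)$ equations in an affine space of relative dimension $\hom(E,M)$. On $W_D^+$ we have $\operatorname{ext}^2(E,M)\le h^0(K)+h^0(K-\xi)\le c$. By (D1), the pull-back of $\mathcal K$ has depth at least
$$v_d+\chi(E,M)-c\ \ge\ 4d+\xi^2/2-n-c\sqrt d .$$
Since $2n=2d+\xi^2/2+O(1)$, Lemma 1.3 gives the claim.

(2) We have $\operatorname{Ext}^2(L\otimes I_Z,R|_D)=0$, and the Euler characteristic of this pair is $\chi(R-L)-\chi(\xi)$. So $\Lambda$ has depth at least $2n+\chi(R-L)-\chi(\xi)$. As $R-L\equiv R+(\xi-I)/2$, Lemma 1.3 gives vanishing in degrees below
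$$d+R^2/2+R\cdot\xi/2-\xi^2/8-c\sqrt d .$$
Now $0<R\cdot\xi\le2R^2+c\sqrt d$. By the Hodge index theorem, $\xi^2\le(R\cdot\xi)^2/R^2\le2R\cdot\xi+c\sqrt d$. The claim follows.

(3) If $D=0$, then $n>0$ and $E$ would split, so $W_D^-$ is empty. Let $D\neq0$. A general linear projection $X\to\mathbb P^2$ gives a form of degree $D\cdot H$ that vanishes on $D$ but not on $2D$. Multiply it by a general section of $(2m-D\cdot H)H-I$. Since $R-L=2R-I-D$, we obtain a map $g:L\to R$ whose restriction to $D$ is nonzero.

The translations $\psi\mapsto\psi+tg|_D$ define a free action of $\mathbb C$ on $W_D^-$, with a geometric quotient. The family of bundles $E$ is constant along each orbit, and hence so is $\mathcal K$. Since $H^i_c(\mathbb C)=0$ for $i\le1$, the Leray spectral sequence finishes the proof. ∎

*Proof of Theorem 0.4.* We first bound the compactly supported cohomology of $Y^{ss}$.

For parts (1) and (3) take $\lambda=2$. The local system $\Lambda$ is defined on $\mathcal V_d$, where it has depth $\ge v_d$. By Lemma 2.2 and (2.1),
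$$H^i_c(Y^{ss},\Lambda)=0\qquad\text{for } i<2d-c\sqrt d .\tag{2.2}$$

For part (2) take $\lambda=1+\epsilon$, with $\epsilon=1/(2H^2)$. Let $\iota:\mathcal V'\to\mathcal V_d$ be the open substack of bundles that are semistable or whose Harder–Narasimhan class satisfies $\xi\cdot H\le2(1-\epsilon)\sqrt{dH^2}$. By Lemma 1.2, $\dim(\mathcal V'\setminus\mathcal N_d)\le(4-\epsilon)d$ for large $d$. So $\Lambda$ extends to $\mathcal V'$, by (D3).

Put $\mathcal K=R\iota_*\Lambda$, which has depth $\ge v_d$. Lemma 2.2(1) applies to it on every $W_D^+$. Lemma 2.2(2) applies on those $W_D^-$ that lie over $\mathcal V'$. For the remaining $D$,
$$D\cdot H\le\big(\sqrt{1+\epsilon}-1+\epsilon\big)\sqrt{dH^2}+c\le\tfrac34\sqrt{d/H^2}+c\le m,$$
so Lemma 2.2(3) applies. Therefore
$$H^i_c(Y^{ss},\Lambda)=0\qquad\text{for } i\le2 .\tag{2.3}$$

Now let $\overline Y$ be defined like $Y^{ss}$, but with $E\in\overline{\mathcal S}_d$. Its points are the stable pairs of Huybrechts and Lehn [HL] for a linear parameter with small positive leading coefficient, equipped with an isomorphism $\det E\cong I$. For this parameter every semistable pair is stable, so the moduli space of pairs is projective [HL]. The space $\overline Y$ is a $\mathbb C^*$-bundle over the closed subset with determinant $I$. Hence $\Sigma=\overline Y/\mathbb R_{>0}$ is compact, and
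$$H^i(\Sigma,j_!\Lambda)=H^{i+1}_c(Y^{ss},\Lambda).$$

A continuous section of $\overline Y\to\Sigma$ gives a map $\Sigma\to\overline{\mathcal S}_d$. Over $\overline{\mathcal M}_d$ this map is proper, and its fibres are the spheres in $\operatorname{Hom}(E,R)$. By Riemann–Roch they have dimension at least $2(\lambda-1)d-c\sqrt d$. Under the hypothesis of (3) we have $\overline{\mathcal S}_d=\overline{\mathcal M}_d$, so (3) follows from (2.2) and proper base change.

In general, let $\Sigma'\subset\Sigma$ be the part over $\overline{\mathcal N}_d$, and consider
$$H^i(\overline{\mathcal S}_d,j_!\Lambda)\longrightarrow H^i(\overline{\mathcal N}_d,j_!\Lambda)\longrightarrow H^i(\Sigma',j_!\Lambda).$$
The sheaf $j_!\Lambda$ has depth $\ge v_d$, because $j$ is affine. So the first map is onto for $i<d-c$, by (D3) and Lemma 1.2. The second map is injective in degrees below the dimension of the spheres. The composite factors through $H^i(\Sigma,j_!\Lambda)$. Thus (1) and (2) follow from (2.2) and (2.3). ∎

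## 3. Deformation of non-locally free sheaves

In this section we prove Theorem 0.5. We begin by showing that the topology of the smoothings of a sheaf depends only on its singularities.

Let $\Delta$ be a finite disjoint union of closed coordinate polydiscs. Consider a flat family of rank two torsion free sheaves near $\Delta$, parametrized by a complex manifold $T$. We assume that it is locally free along $\partial\Delta$ and has a resolution $\alpha:\mathcal E_1\to\mathcal E_0$ by vector bundles. We call it *complete* if the Kodaira–Spencer map to $H^0(\Delta,\mathcal Ext^1(E_t,E_t))$ is onto for every $t$. The family on a neighbourhood of $Q$ in $\overline{\mathcal N}_d$ is complete, because $H^2(\operatorname{ad}E^{\vee\vee})=0$.

**Lemma 3.1.** *Let an analytic set $Q$ lie in the bases $T,T'$ of two complete families, and let the families be identified over $Q$. Then the germs along $Q$ of the locally free loci $T^\circ$ and $T'^\circ$ are homotopy equivalent. Their local systems correspond, and $(Rj_*\Lambda)|_Q$ is the same for both. These identifications are compatible with shrinking $Q$ and $\Delta$, and with the underlying topological bundles.*

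*Proof.* On each polydisc we use the Hilbert algebra of power series $\sum a_{ik}u^iv^k$ with $\sum(1+i)^2(1+k)^2|a_{ik}|^2<\infty$. It contains the functions holomorphic near the polydisc, and the ideal of an interior point is generated by the two coordinates centred there.

Over $T\times T'$, replace $\alpha$ by $\alpha\oplus\mathrm{id}_{\mathcal E_0'}$ and $\alpha'$ by $\alpha'\oplus\mathrm{id}_{\mathcal E_0}$. Let $\Xi$ be the set of $(t,t',g_0,g_1)$, where $g_0,g_1$ are invertible matrices over this algebra and $g_0\alpha_t=\alpha'_{t'}g_1$. The derivative of this equation in $(g_0,g_1)$ has cokernel $H^0(\Delta,\mathcal Ext^1(E_t,E_t))$. By completeness, the tangent space of either $T$ or $T'$ maps onto this cokernel. So $\Xi$ is a Hilbert manifold, and both projections $\Xi\to T$ and $\Xi\to T'$ are submersions. The preimages of $T^\circ$ and $T'^\circ$ in $\Xi$ coincide.

Locally on $Q$, the given isomorphism and its inverse lift to maps between $\mathcal E_0$ and $\mathcal E_0'$. The lifts form affine spaces. So they can be chosen continuously on $Q$, uniquely up to homotopy. By Schanuel's construction they give a continuous lift $Q\to\Xi$. Near this lift, $\Xi$ is a bundle of balls over a neighbourhood of $Q$ in $T$, and likewise in $T'$. This proves the first assertions.

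The construction commutes with restriction, and over $\Xi$ the two families are isomorphic on $\Delta$. This gives the compatibilities. ∎

Our model is the moduli space $\overline J_l$ of rank two torsion free sheaves on $\mathbb P^2$ with $c_2=l$, framed along the line at infinity. Let $J_l$ be its locally free locus, which is the space of framed instantons on $S^4$ [Do1]. We use the following facts.

- $\overline J_l$ is smooth of dimension $4l$ and carries a complete family. It is projective over the affine variety $\mathcal U_l=\bigsqcup_bJ_b\times\operatorname{Sym}^{l-b}\mathbb C^2$, which scaling contracts to the point $l\cdot0$ [Na, NY].
- The fibres of $\overline J_l\to\mathcal U_l$ are products of punctual Quot schemes $Q_k$, and $\dim Q_k=2k-1$ [EL].
- $J_1\simeq\mathbb{RP}^3$, and $\pi_1J_l=\mathbb Z/2$ for $l\ge1$ [Hu]. The generator $z$ of $\pi_1J_1$ maps to the generator of $\pi_4SU(2)$.
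- The map $J_l\to\Omega^4_lBSU(2)$ is a homology isomorphism in a range tending to infinity with $l$ [BHMM].

Let $\Lambda$ be a rank one local system on $J_l$, either trivial or the sign system $\varepsilon$. Let $\mathcal F_l$ be the restriction to $\operatorname{Sym}^l\mathbb C^2$ of its derived direct image on $\mathcal U_l$. The stalk of $\mathcal F_l$ at $l\cdot 0$ is $H^*(J_l,\Lambda)$.

In the situation of Theorem 0.5, let $\mathcal F$ be the direct image of $(Rj_*\Lambda)|_Q$ under the cycle map $Q\to\operatorname{Sym}^lX$. Then $H^*(T^\circ,\Lambda)=H^*(\operatorname{Sym}^lX,\mathcal F)$. By Lemma 3.1, near a point $\sum l_ix_i$ the complex $\mathcal F$ is the external product of the $\mathcal F_{l_i}$, and so is $\mathcal F_l$.

The coordinates and trivializations involved can be chosen to depend holomorphically on the $x_i$ and on $F$. Applying Lemma 3.1 with these parameters, we find that $\mathcal F$ is locally constant along the partition strata of $\operatorname{Sym}^lX$, and also as $F$ varies. This gives two consequences.

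- For any local system $\Lambda$ on $\mathcal N_d$, the groups $H^*(T^\circ,\Lambda)$ form local systems on $\mathcal N_{d-l}$.
- If $V\subset X$ is an open ball, then $H^*(\operatorname{Sym}^lV,\mathcal F)$ is the stalk at $l\cdot x$, for any $x\in V$.

**Lemma 3.2.** *For $l\ge1$, we have $H^i_c(\operatorname{Sym}^l\mathbb C^2,\mathcal F_l)=0$ for $i<2l+2$.*

*Proof.* Translations split off a factor $\mathbb C^2$ from $\overline J_b$. The other factor is smooth of dimension $4b-2$, and is projective over an affine variety with fibres of dimension at most $2b-1$. Since $j$ is affine, (D2) shows that for $b\ge1$, every local system on $J_b$ has $H^i_c=0$ for $i<2b+3$.

The direct image of $\Lambda$ on the affine variety $\mathcal U_l$ has depth $\ge4l$, so its $H^i_c$ vanishes for $i<4l$. On the stratum $J_b\times\operatorname{Sym}^{l-b}\mathbb C^2$ this complex is, locally on $J_b$, the pull-back of $\mathcal F_{l-b}$. By induction on $l$, its $H^i_c$ on each stratum with $b\ge1$ vanishes for $i<2l+3$. The lemma follows by excision. ∎

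Put $A=\bigoplus_{l\ge0}H_*(J_l;\Bbbk)$, and call $l$ the *weight*. The maps from a stalk of $\mathcal F_l$ to nearby stalks dualize to a product on $A$. It is associative and graded commutative, because ordered configuration spaces in $\mathbb R^4$ are simply connected. Let $\sigma\in H_0(J_1)$ be the class of a point, and put $\overline A=A\otimes^{\mathbb L}_{\Bbbk[\sigma]}\Bbbk$. We call a complex *$q$-connective* if its homology vanishes in total degrees below $q$.

**Lemma 3.3.** *The weight $l$ part $\overline A(l)$ is $l$-connective, and $H^i(J_l,\varepsilon)=0$ for $i<l$.*

*Proof.* We use induction on $l$. The first assertion holds for $l\le2$ by the facts about $\pi_1$ recalled above. Let $l\ge3$, and consider the spectral sequence dual to
$$H^p_c(\operatorname{Sym}^l\mathbb C^2,\mathcal H^q\mathcal F_l)\Rightarrow H^{p+q}_c(\operatorname{Sym}^l\mathbb C^2,\mathcal F_l).$$
The Fox–Neuwirth cell decomposition identifies its $E^2$-term with the homology of the fourfold bar construction $\operatorname{Bar}^4A$ in weight $l$; see [Fr] for this cell structure on the iterated bar complex.

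The algebra $\operatorname{Bar}^2\Bbbk[\sigma]$ is a divided power algebra on a class of weight $1$ and degree $2$. So $S=\operatorname{Bar}^4\Bbbk[\sigma]$ is $(2w+2)$-connective in each weight $w\ge1$. The bar construction preserves pushouts. Hence $(\operatorname{Bar}^4A)(l)$ has a filtration with quotients
$$S(w)\otimes(\operatorname{Bar}^4\overline A)(l-w),\qquad 0\le w\le l .$$
By induction, the quotients with $w\ge1$ are $(l+5)$-connective. Also by induction, the cone of $\overline A(l)[4]\to(\operatorname{Bar}^4\overline A)(l)$ is $(l+5)$-connective.

Now $\overline A(l)$ is the two-term complex $\sigma:A(l-1)\to A(l)$. So in total degrees $\le l+4$, the term $E^2$ lies in the columns $p=4,5$. In total degrees $\le l+3$, it equals the homology of $\overline A(l)[4]$. No differential can enter or leave these latter groups. They vanish by Lemma 3.2, which proves the first assertion.

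For $\varepsilon$, the case $l=1$ is clear. Let $l\ge2$. The Fox–Neuwirth cells of configurations of $p$ points in $\mathbb R^4$ have dimension at least $p+3$. By induction, $H^i_c(\mathcal F_l)$ therefore vanishes for $i<l+5$ on each stratum with $p\ge2$ points. The remaining stratum is closed and contributes $H^{i-4}(J_l,\varepsilon)$. Lemma 3.2 and excision finish the proof. ∎

*Proof of Theorem 0.5.* Let $\mathcal D$ be the poset of open subsets of $X$ diffeomorphic to finite disjoint unions of open balls. For $V\in\mathcal D$, let $\mathcal B(V)$ classify the topological bundles with determinant $I$ and $c_2=d$ that are identified with $F$ outside a compact subset of $V$. It is a union of components of $(\Omega^4BSU(2))^{\pi_0V}$. Since $BSU(2)$ is 3-connected, nonabelian Poincaré duality [Lu, 5.5.6.6] gives
$$\mathcal B_d\simeq\operatorname{hocolim}_{V\in\mathcal D}\mathcal B(V).\tag{3.1}$$
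On the other hand, the sets $V$ containing a given finite set form a cofiltered poset. Therefore
$$R\Gamma(\operatorname{Sym}^lX,\mathcal F)\simeq\operatorname{holim}_{V\in\mathcal D}R\Gamma(\operatorname{Sym}^lV,\mathcal F).\tag{3.2}$$

These two diagrams are related as follows. On the locally free part of $Q\times X$, the universal sheaf is identified with $F$. Extend this to a continuous isomorphism, preserving determinants, on an open subset $\Omega\subset T\times X$. The bundles $t\in T^\circ$ with $\{t\}\times(X\setminus V)\subset\Omega$ map to $\mathcal B(V)$, compatibly with inclusions. We thus obtain natural maps $R\Gamma(\mathcal B(V),\Lambda)\to R\Gamma(\operatorname{Sym}^lV,\mathcal F)$.

We claim that for every rank one local system $\Lambda$ on $\mathcal B_d$,
$$H^i(\mathcal B_d,T^\circ;\Lambda)=0\qquad\text{for } i\le l .\tag{3.3}$$

Suppose first that $z$ acts nontrivially on $\Lambda$. A loop space has no cohomology with coefficients in a nontrivial rank one local system, so $H^*(\mathcal B_d,\Lambda)=0$ by (3.1). The stalks of $\mathcal F$ vanish in degrees below $l$, by Lemma 3.3. This proves (3.3) in this case.

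Otherwise, by (1.1), $\Lambda$ comes from a local system $\chi$ on $X$. Twist the weight $w$ part of $A$ by $\chi^{\otimes w}$. For such a local system of commutative algebras, write $\int_XA$ for the homotopy colimit over $\mathcal D$ of the functor $V\mapsto A^{\otimes\pi_0V}$. By [Lu, 5.5.3.8], this is the colimit over $X$ in $E_\infty$-algebras. So $\int_X$ commutes with pushouts and localization. It also preserves the property of being $aw$-connective in every weight $w$, for fixed $a$.

By [BHMM], $H_*(\Omega^4BSU(2))=A[\sigma^{-1}]$. Hence the map of homology spectral sequences of (3.2) and (3.1) is, on $E^2$, the weight $l$ part of
$$\int_XA\longrightarrow\int_XA[\sigma^{-1}]=\Big(\int_XA\Big)[\sigma^{-1}].\tag{3.4}$$
Here $\sigma$ acts at a base point of $X$.

The complex $\int_XA$ has a filtration with quotients $\big(\int_X\Bbbk[\sigma]\big)\otimes\big(\int_X\overline A\big)(w)$. The second factor is $w$-connective by Lemma 3.3. On the first factor, the cone of $\sigma$ in weight $u$ is $C_*(\operatorname{Sym}^uX,\operatorname{Sym}^{u-1}X;\chi)$.

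This last complex is $\max(u,2u-c)$-connective. To see this, decompose $X$ into cells with a single vertex. The Borel–Moore homology of $\operatorname{Sym}^u\mathbb R^k$ is that of $(\operatorname{Bar}^k\Bbbk[\sigma])(u)$. For $k=1$ it lies in degree $u$ and vanishes if $u\ge2$. For $k\ge2$ it is $2u$-connective.

Consequently the cone of $\sigma$ on $\int_XA$ is $w$-connective in each weight $w$. So in weight $l$, the map (3.4) is bijective on homology in total degrees below $l$ and onto in degree $l$. The same then holds on the abutments. This proves (3.3).

Next we show that $\pi_1T^\circ$ is abelian for $l\ge2$. The part of $T^\circ$ over configurations of distinct points is, up to homotopy, an $(\mathbb{RP}^3)^l$-bundle over the configuration space. Its fundamental group is $G\wr S_l$, where $G$ is the fundamental group of an $\mathbb{RP}^3$-bundle over $X$. The part of $T^\circ$ over a small neighbourhood of $\sum l_ix_i$ has the homotopy type of $\prod J_{l_i}$. It is connected, and its fundamental group is generated by copies of $z$. By van Kampen's theorem, $G\wr S_l\to\pi_1T^\circ$ is onto.

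An exchange of two points inside a ball maps to $1$ or $z$, and $z$ is central in $G^l$. So the $l$ mutually commuting copies of $G$ have the same image, and this image is all of $\pi_1T^\circ$. Hence $\pi_1T^\circ$ is abelian. By (3.3) with constant coefficients, it equals $H_1(\mathcal B_d,\mathbb Z)=\pi_1\mathcal B_d$. Lemma 1.1 now gives (1).

For (2), repeat the argument with the constant sheaf on $Q$, the fibre $BSU$, and the algebra $A=\bigoplus H_*(Q_l)$. No smoothing is involved, so $F$ need not be regular. By Bott periodicity, the map $Q_l\to\Omega^4_lBSU\simeq BU$ classifies the tautological bundle, up to sign.

The space $\overline J_l$ retracts onto $Q_l$. Its integral cohomology is generated by the Chern classes of the tautological bundle [MN]. It is torsion free, with Poincaré series [NY]
$$\sum_lP_t(Q_l)\,s^l=\prod_{k\ge1}\frac1{(1-s^kt^{4k-4})(1-s^kt^{4k-2})}.$$
Thus $A$ embeds in $H_*(\mathbb Z\times BU)$, and $\sigma$ is injective on $A$. The series shows that $A[\sigma^{-1}]=H_*(\mathbb Z\times BU)$ and that $\overline A(w)$ is $2w$-connective. So the cone of $\sigma$ on $\int_XA$ is $(2w-c)$-connective in weight $w$. This proves (2). ∎

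## 4. Proof of the main theorems

Let $R$ now be a very large multiple of $H$. Let $\Sigma^{st}_d$ be the space of pairs $(E,\phi)$ with $E\in\overline{\mathcal M}_d$ and $0\ne\phi:E\to R$, modulo positive scalars. Let $\Sigma_d$ and $\Sigma_d^\circ$ be its parts over $\overline{\mathcal N}_d$ and $\mathcal N_d$.

The map $\Sigma_d^{st}\to\overline{\mathcal M}_d$ is proper, and its fibres are spheres whose dimension grows with $R$. Each argument below involves finitely many degrees and finitely many values of $c_2$. We take $R$ so large that these spheres do not contribute.

Call two pairs equivalent if they induce isomorphic pairs $(E^{\vee\vee},\phi)$. Let $\pi:\Sigma^{st}_d\to U^{st}_d$ be the quotient map, and let $U_d=\pi(\Sigma_d)$, an open subset.

**Lemma 4.1.** *$U^{st}_d$ is a locally compact Hausdorff space. The map $\pi$ is proper, and its fibres are the Quot schemes of the double duals. The space $U_{d-1}$ is a closed subspace of $U_d$ with complement $\Sigma_d^\circ$, and similarly for $U^{st}_d$.*

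*Proof.* Before dividing by scalars, the relation is constructible. We check that it is closed, and proper over the first factor, by the valuative criterion.

Take two families over a punctured disc whose double duals are related by an isomorphism $g$, and suppose the first has a stable limit. By the compactness used in §2, the second has a semistable limit after rescaling $\phi'$. A multiple of $g$ by a power of the coordinate specializes to a nonzero map between the double duals of the limits. By stability this map is an isomorphism. Since $\det g=1$ and $\phi'g=\phi$, no rescaling of $g$ or $\phi'$ was needed. So the limit of the second family exists and is equivalent to that of the first.

The last assertion follows by using the space of colength one inclusions $E'\subset E$, which is proper over $\Sigma_d^{st}$ and over $\Sigma^{st}_{d-1}$, and maps onto the latter. ∎

Thus $U_d$ is stratified by the spaces $\Sigma_b^\circ$ with $b\le d$. Every local system $\Lambda$ on $\Sigma_b^\circ$ comes from $\mathcal N_b$, and proper base change gives
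$$H^i(U_b,j_!\Lambda)=H^i(\overline{\mathcal N}_b,j_!\Lambda).\tag{4.1}$$
The same holds for $U^{st}_b$ and $\overline{\mathcal M}_b$.

**Lemma 4.2.** *Given $b$ and $q$, there is $b'$ such that, for all large $R$, there is a $q$-connected map $Y'\to\Sigma_b^\circ$ whose composite with $\Sigma_b^\circ\to U_{b'}$ is null-homotopic.*

*Proof.* Let $R_0$ be a large multiple of $H$, so that the spaces $\operatorname{Hom}(E,R_0)$ form a vector bundle over $\mathcal N_b$. Let $Y'$ be the open subset of maps with isolated zeros.

Fix $q+1$ ample curves in general position. A map vanishing on a curve vanishes at some point of each of them. For large $R_0$ this is a condition of codimension at least $q+1$. So $Y'\to\mathcal N_b$ is $q$-connected. Multiplication by a fixed section of $R-R_0$ then gives a $q$-connected map $Y'\to\Sigma_b^\circ$.

A point of $Y'$ is an extension class $e\in\operatorname{Ext}^1(R_0\otimes I_Z,L)$, where $L=I-R_0$ and $Z$ has a fixed length $n\ge1$. Choose a finite set $Z_0$ of $n_0$ points, so large and general that no curve of degree at most $(2R_0-I)\cdot H+|K\cdot H|$ contains $n_0-n$ of them. By the Cayley–Bacharach criterion, some class $e_0\in\operatorname{Ext}^1(R_0\otimes I_{Z_0},L)$ has a locally free middle term.

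Take any subscheme $Z'$ of length $n+n_0$ containing $Z$ and $Z_0$, and form
$$(1-t)e+te_0\in\operatorname{Ext}^1(R_0\otimes I_{Z'},L),\qquad0\le t\le1 .$$
This defines a family of torsion free sheaves with $c_2=b'=b+n_0$, each with a map to $R_0$. The double dual $F_t$ does not depend on $Z'$. It is an extension of $R_0\otimes I_{Z_t}$ by $L$, where $Z_t\supset Z_0\setminus Z$ if $t\ne0$.

We check that $F_t$ is regular for $t\ne0$. A destabilizing line subsheaf would give a curve of small degree through $Z_t$, so $F_t$ is stable. Let $\theta:F_t\to F_t\otimes K$ be traceless. For the same reason, the induced map $L\to(R_0+K)\otimes I_{Z_t}$ vanishes. So $\theta$ acts on $L$ by some $\omega\in H^0(K)$. Then $\theta-\omega$ induces a map $R_0\to F_t\otimes K$, which vanishes by stability. Thus $\theta=\omega$, and $\theta=0$ because it is traceless.

The space of choices $(e,Z')$ is proper and surjective over $Y'$. So our family descends to a continuous homotopy $Y'\times[0,1]\to U_{b'}$. It starts at the given map and ends at a constant map. ∎

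**Proposition 4.3.** *For large $d$, the map $\pi_1\mathcal N_d\to\pi_1\mathcal B_d$ is an isomorphism.*

*Proof.* Choose $b_0$ so that $\mathcal N_b$ is connected and Theorem 0.4(2) holds for all $b\ge b_0$. Let $\mathcal G$ be a sheaf on $U_d$ that is locally constant on each stratum. By (4.1),
$$H^0(U_d,\mathcal G)=H^0(U_b,\mathcal G)\qquad\text{for } b_0\le b\le d .\tag{4.2}$$

Let $b_1$ be given by Lemma 4.2 for $b_0$ and $q=2$. We claim that for $b\ge b_1$, every local system on $U_b$ is constant. By Lemma 4.2, such a system is constant on $\Sigma_{b_0}^\circ$. The map $\pi_1\mathcal N_{b_0}\to\pi_1\overline{\mathcal N}_{b_0}$ is onto, so the system is constant on $\Sigma_{b_0}$. The fibres of $\pi$ are connected, so it is constant on $U_{b_0}$. By (4.2) its sections extend to $U_b$, which proves the claim.

Let $d\ge b_1+2$, put $\Gamma=\pi_1\mathcal N_d$, and let $\Lambda$ be any local system on $\mathcal N_d$. Pull $j_*\Lambda$ back to $\Sigma_d$, and let $\mathcal G$ be its direct image on $U_d$. By §3, $\mathcal G$ is locally constant on the strata. Its stalk at $(F,\phi)$ is $\Lambda^{\Gamma_F}$, where $\Gamma_F\subset\Gamma$ is the image of $\pi_1T^\circ$.

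On $U_{d-2}$, the map $\Gamma_F\to\pi_1\mathcal B_d$ is an isomorphism, by Theorem 0.5. For $F'$ near $F$ we have $\Gamma_{F'}\subset\Gamma_F$, so these groups are equal. Thus $\mathcal G$ is locally constant on $U_{d-2}$, and hence constant there. By (4.2), $\Lambda^\Gamma=\Lambda^{\Gamma_F}$. Taking for $\Lambda$ the functions on $\Gamma/\Gamma_F$, we get $\Gamma=\Gamma_F\cong\pi_1\mathcal B_d$. ∎

It follows that for large $b$, Theorem 0.4(1) applies to every local system on $\mathcal N_b$. By (D3) and Lemma 1.2, the inclusions $\mathcal N_b\subset\mathcal M_b$ and $\overline{\mathcal N}_b\subset\overline{\mathcal M}_b$ are $(b-c)$-connected. So Theorem 0.4(3) likewise applies to every local system on $\mathcal M_b$.

*Proof of Theorem 0.1.* Let $\Lambda$ be a rank one local system on $\mathcal B_d$. Pull $Rj_*\Lambda$ back to $\Sigma_d$, and let $\mathcal G$ be its derived direct image on $U_d$. In the degrees we consider, $H^*(U_d,\mathcal G)=H^*(\mathcal N_d,\Lambda)$.

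The map $\mathcal N_d\to\mathcal B_d$ induces a morphism to $\mathcal G$ from the constant complex on $U_d$ with value $R\Gamma(\mathcal B_d,\Lambda)$. On stalks it is the map of Theorem 0.5(1). So on the stratum $\Sigma_b^\circ$, its cone has locally constant cohomology sheaves $\mathcal H^q$, which vanish for $q<d-b-c$.

By (4.1) and Theorem 0.4(1), $H^p(U_b,j_!\mathcal H^q)=0$ for $p<b-c$. For bounded $b$ this holds trivially after enlarging $c$. Hence the cone has no cohomology in degrees below $d-c$. Therefore
$$H^*(U_d,\Bbbk)\otimes H^*(\mathcal B_d,\Lambda)\longrightarrow H^*(\mathcal N_d,\Lambda)\tag{4.3}$$
is an isomorphism in these degrees.

Let $0<i<d-c$. With constant coefficients, (4.3) shows that $H^i(U_d)\to H^i(\Sigma_d^\circ)$ is injective. By (4.1) and Theorem 0.4(1), $H^i(U_{d'})\to H^i(U_d)$ is onto for $d'\ge d$. By Lemma 4.2, the composite of these two maps is zero for large $d'$. Thus
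$$H^i(U_d,\Bbbk)=0\qquad\text{for } 0<i<d-c .\tag{4.4}$$

Since $U_d$ is connected, (4.3) becomes an isomorphism $H^i(\mathcal B_d,\Lambda)\cong H^i(\mathcal N_d,\Lambda)$ for $i<d-c$. By Proposition 4.3 and Lemma 1.1, the map $\mathcal N_d\to\mathcal B_d$ is $(d-c)$-connected. The inclusion $\mathcal N_d\subset\mathcal M_d$ is also $(d-c)$-connected, and the theorem follows. ∎

*Proof of Theorem 0.3.* Let $\Lambda$ be a rank one local system on $\overline{\mathcal B}_d$. Repeat the preceding argument with $\mathcal G=R\pi_*\Lambda$, using Theorem 0.5(2). Together with (4.4), this shows that $H^i(\overline{\mathcal B}_d,\Lambda)\cong H^i(\overline{\mathcal N}_d,\Lambda)$ for $i<d-c$.

The group $\pi_1\overline{\mathcal N}_d$ is a quotient of $\pi_1\mathcal N_d$, so it is abelian. It therefore equals $\pi_1\overline{\mathcal B}_d$. The first assertion follows from Lemma 1.1 and the connectivity of $\overline{\mathcal N}_d\subset\overline{\mathcal M}_d$.

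Now assume that no line bundle has degree $\frac12I\cdot H$, and work on $U^{st}_d$. The sheaves $R^q\pi_*\Lambda$ are locally constant on its strata, since the Quot schemes of a family of bundles form a locally trivial family. On the stratum with $c_2=b$, the cone begins in degree $2(d-b)-c$, by Theorem 0.5(2). Its cohomology sheaves contribute only from degree $2b-c\sqrt{|b|}-c$ on, by Theorem 0.4(3). Hence
$$H^*(U^{st}_d,\Bbbk)\otimes H^*(\overline{\mathcal B}_d,\Lambda)\longrightarrow H^*(\overline{\mathcal M}_d,\Lambda)$$
is an isomorphism in degrees below $2d-c\sqrt d$.

Let $0<i<2d-c\sqrt d$. By Theorem 0.4(3), $H^i(U^{st}_{d'})\to H^i(U_d^{st})$ is onto for $d'\ge d$. For $d'>2d+c$, the maps
$$H^i(U^{st}_{d'})\longrightarrow H^i(\overline{\mathcal M}_{d'})\longrightarrow H^i(\overline{\mathcal N}_{d'})$$
are injective. Their composite factors through $H^i(U_{d'})$, which vanishes by (4.4). So $H^i(U_d^{st})=0$, and Lemma 1.1 gives the second assertion.

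Finally, let $X=\mathbb P^2$ and $I=\mathcal O(-1)$. Then $H^0(E)=H^2(E)=0$ for every stable $E$, so the spaces $H^1(E)$ form a vector bundle of rank $d-1$. Its K-theory class comes from $\overline{\mathcal B}_d$, where it restricts, up to sign, to the universal class on $\Omega^4_0BSU\simeq BU$. Its $d$-th Chern class is therefore a nonzero class on $\overline{\mathcal B}_d$ that vanishes on $\overline{\mathcal M}_d$. ∎

*Proof of Theorem 0.2.* We adapt the Dirac operator argument of [AJ]. Choose a line bundle $\Theta$ with $2\Theta=K-I$. The Dirac operator $\bar\partial+\bar\partial^*$ on $\Lambda^{0,*}\otimes E\otimes\Theta$ is defined for every connection. Since $\det(E\otimes\Theta)=K$, this bundle is locally a tensor product of two quaternionic bundles. So the operator is real. The negative of its index is a class $\alpha\in KO(\mathcal B_d)$, of rank $-\chi(E\otimes\Theta)=N$.

A nonzero section $s$ of $E\otimes\Theta$ gives a nonzero section $s^2$ of $\operatorname{ad}E\otimes K$. Hence $H^0(E\otimes\Theta)=0$ on $\mathcal N_d$. If $K\cdot H\le0$, the same holds on all of $\mathcal M_d$, by stability. By duality $H^2(E\otimes\Theta)=0$ as well. On these stacks $\alpha$ is therefore represented by a real vector bundle of rank $N$, and $w_{N+1}(\alpha)=0$.

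On $\mathcal B_d$ this class is nonzero. To see this, insert the generator of $\pi_1\Omega^4_0BSU(2)$ in $N+1$ disjoint balls. We obtain a map $(S^1)^{N+1}\to\mathcal B_d$. The index has nonzero first Stiefel–Whitney class along this generator, because the kernel of the Dirac operator is the nontrivial line bundle on $J_1\simeq\mathbb{RP}^3$. By excision, the total Stiefel–Whitney class of $\alpha$ on the torus is $\prod(1+x_i)$, where the $x_i$ are the standard generators of $H^1$. So $w_{N+1}(\alpha)\ne0$.

The maps in question are thus not injective on $H^{N+1}(\,\cdot\,;\mathbb Z/2)$, and cannot be $(N+1)$-connected. ∎
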